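\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=red]{hyperref}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
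\newtheorem{example}[thm]{Example}

\begin{document}

\title[An Index Obstruction to Directional Bases]{An Index Obstruction to Curvelet, Shearlet and Hardy Space Wavelet Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no Riesz basis of $L^2(\R^2)$ consists of well localized curvelets or shearlets, and that no Riesz basis of the Hardy space $H^2(\R)$ consists of well localized wavelets. The second result answers a question of Seip under an optimal moment condition. Both come from a single theorem about wave packet systems in $L^2(\R^n)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the redundancy of directional multiscale representations cannot be removed. Roughly speaking, functions each of which lives near one point of $\R^n$ and oscillates in one direction never form a Riesz basis of $L^2(\R^n)$. When $n$ is even this remains true if the direction is prescribed only up to sign, as it must be for real-valued functions. We work with an abstract class of families, called wave packet systems, which is defined by summability conditions on the tails of the functions. No lattice, group or multiresolution structure is assumed.

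We apply this to two problems. The first concerns curvelets \cite{CD} and shearlets \cite{GKL}. These systems were designed for functions with singularities along curves, and systems of this kind almost diagonalize Fourier integral operators \cite{Sm,CDe}. The well localized constructions, including the compactly supported ones of \cite{KKL}, are frames. The known orthonormal bases give something up: the shearlet bases of \cite{GLLWW} have discontinuous Fourier transforms, and the orthonormal wave atoms of \cite{DY} oscillate in two directions at once. Whether a well localized basis exists has, as far as we know, remained open. The earlier negative results concern particular methods of construction. Houska \cite{Ho} ruled out shearlet scaling functions with good decay or regularity, while Durand \cite{Du} and Yin and Daubechies \cite{YD} found obstructions to regularity for directional wavelets built from certain filter banks. We prove that there is no Riesz basis of $L^2(\R^2)$ made of parabolic molecules of a fixed low order, whatever their positions, scales and directions (Corollary~\ref{curvelets}). The tail exponent in our general criterion is optimal (Proposition~\ref{sharp}). For shearlets it is enough that the generators have continuous Fourier transforms with mild decay (Corollary~\ref{shearlets}). We also show that a well localized orthonormal wavelet basis of $L^2(\R^2)$ cannot have all its frequency supports in double cones narrower than a right angle (Theorem~\ref{rightangle}).

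The second problem concerns the Hardy space $H^2(\R)$. Auscher \cite{Au} proved that it has no regular orthonormal wavelet, and no biorthogonal pair of regular wavelets. This does not cover Riesz bases, since the dual of a wavelet Riesz basis need not be a wavelet system. Seip's density theorems \cite{Se2} exclude the wavelets which correspond to Bergman kernels. The question whether some Schwartz function generates a wavelet Riesz basis of $H^2(\R)$ goes back to Seip \cite{Se1} and is listed as open in \cite{BR}. We show that the answer is no. In fact, some generator of such a basis must satisfy $\int\abs{x}\abs{\psi(x)}^2dx=\infty$, and the power of $\abs{x}$ is optimal (Corollary~\ref{hardy}).

Our method comes from Mitkovski and Wick \cite{MW}, who read off the compactness of an operator on a Bergman-type space from its action on the normalized reproducing kernels. They cover the underlying space by disjoint sets $F_j$ whose enlargements $G_j$ have bounded overlap. Estimates on the individual kernels dispose of the part of the operator that connects $F_j$ with the complement of $G_j$, and the remaining blocks can be estimated one at a time. We run this argument twice, in position and in direction, with wave packets in place of kernels. It shows that a basis of wave packets would turn singular integral operators into compact perturbations of diagonal operators. This is impossible, because some of these operators have nonzero Fredholm index. The decomposition is also close to Kasparov's lemma in $K$-homology \cite[Section 5.4]{HR}, and the index as an obstruction to diagonalization is the starting point of \cite{BDF}. Topological obstructions to localized bases are familiar for Wannier functions; see \cite{LT,MMP} and the recent converse in \cite{Bol}.

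Section~\ref{systems} defines wave packet systems, gives examples and collects the tools. Section~\ref{rkt} contains the localization argument. Section~\ref{bases} proves the main theorem and then treats curvelets, shearlets, Hardy space wavelets and directional wavelets in turn.

\section{Wave packet systems}\label{systems}

We write $\hat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$. The notation $A\lesssim B$ means $A\le CB$ with a constant independent of the running indices, and $A\simeq B$ means $A\lesssim B\lesssim A$. The essential norm of an operator is $\norm{T}_e$, and $T\equiv T'$ means that $T-T'$ is compact.

There are two choices for the space of directions $\Sigma$. In the \textit{one-sided} case $\Sigma=S^{n-1}$ and $d(\om,\om')=\abs{\om-\om'}$. In the \textit{two-sided} case $\Sigma=S^{n-1}/\{\pm1\}$ and $d(\om,\om')=\min\abs{\om\pm\om'}$. The direction of $\xi\neq0$ is denoted by $[\xi]\in\Sigma$. For a bounded function $m$ on $\Sigma$, $m(D)$ is the Fourier multiplier with symbol $m([\xi])$. Multiplication by $f$ is denoted by $M_f$.

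A countable family $\{\psi_\la\}_{\la\in\La}$ in $L^2(\R^n)$ is a \textit{wave packet system of aperture $\delta\ge0$} if it has the following properties.

\begin{itemize}
\item[A.1] The synthesis operator $S:\ell^2(\La)\to L^2(\R^n)$, $Se_\la=\psi_\la$, is bounded.

\item[A.2] We are given nonempty open sets $\Om\subset\R^n$ and $\Gamma\subset\Sigma$ and a partition $\La=\La_0\cup\La_1$. Each $\la\in\La_0$ has a position $x_\la\in\R^n$ and a direction $\om_\la\in\Sigma$. The restriction of $S$ to $\ell^2(\La_i)$ is denoted by $S_i$.

\item[A.3] For every compact $F\subset\Om$ and every $r>0$,
$$
\sum_{\la\in\La_0,\ x_\la\in F}\int_{\abs{x-x_\la}>r}\abs{\psi_\la}^2dx+\sum_{\la\in\La_0}\int_{F\cap\{\abs{x-x_\la}>r\}}\abs{\psi_\la}^2dx<\infty.
$$

\item[A.4] For every compact $F\subset\Om$ and every $r>\delta$,
$$
\sum_{\la\in\La_0,\ x_\la\in F}\int_{d([\xi],\om_\la)>r}|\hat\psi_\la|^2d\xi<\infty.
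$$

\item[A.5] The operator $M_fm(D)S_1$ is compact for all $f\in C_c(\Om)$ and $m\in C_c(\Gamma)$.
\end{itemize}

The family is a Riesz basis exactly when $S$ is invertible. The set $\La_1$ collects the elements that are irrelevant at high frequencies over $\Om\times\Gamma$. Property A.5 holds if $\La_1=\La'\cup\La''$, where
\begin{gather}
\sum_{\la\in\La'}\int_F\abs{\psi_\la}^2dx<\infty\quad\text{for every compact }F\subset\Om,\label{rest1}\\
\hat\psi_\la=0\ \text{ on }\{\abs{\xi}>R,\ [\xi]\in\Gamma\}\quad\text{for some $R$ and all }\la\in\La''.\label{rest2}
\end{gather}
Indeed, on $\ell^2(\La')$ the operator $M_fS$ is Hilbert--Schmidt, and $M_f$ commutes with $m(D)$ modulo compact operators by Lemma~\ref{commutator} below. On $\ell^2(\La'')$ we may replace $m(D)$ by a multiplier with bounded support, whose product with $M_f$ is Hilbert--Schmidt.

\subsection{Basic Examples}

Property A.1 is assumed in each of the following examples.

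\begin{example}\label{moments} Moment conditions. Suppose that $c_0=\inf\norm{\psi_\la}>0$. Suppose also that there are positions $x_\la$, directions $\om_\la$, scales $s_\la\ge1$, and numbers $p>n$ and $\ep>0$ such that
\begin{equation}\label{mom}
\begin{gathered}
\int\abs{x-x_\la}^p\abs{\psi_\la}^2dx+\int d([\xi],\om_\la)^p|\hat\psi_\la|^2d\xi\lesssim s_\la^{-n-\ep},\\
\int\abs{\xi}|\hat\psi_\la|^2d\xi\lesssim s_\la.
\end{gathered}
\end{equation}
Then we have a system of aperture zero with $\Om=\R^n$, $\Gamma=\Sigma$ and $\La_1=\emptyset$.

To see this, fix a unit cube $Q$ and $s\ge1$. Let $K$ be the frequency cutoff to $\{\abs{\xi}\le Rs\}$, followed by the spatial cutoff to the $R$-neighborhood of $Q$. By Chebyshev's inequality there is $R$, independent of $Q$ and $s$, such that $\norm{K\psi_\la}\ge c_0/2$ whenever $x_\la\in Q$ and $s_\la\le s$. Since
$$
\sum_\la\norm{K\psi_\la}^2\le\norm{S}^2\norm{K}_{HS}^2\lesssim s^n,
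$$
there are $\lesssim s^n$ such indices. Hence $\sum_{x_\la\in Q}s_\la^{-n-\ep}\lesssim1$, uniformly in $Q$. Chebyshev's inequality now gives A.4 and bounds the first sum in A.3. The second sum in A.3 is $\lesssim\sum_Q\max(r,\dist(Q,F))^{-p}$, where $Q$ runs over the integer cubes. This is finite because $p>n$.
\end{example}

\begin{example}\label{molecules} Curvelets and $\alpha$-molecules. Let $n\ge2$, $0<\alpha<1$ and
$$
\psi_\la(x)=\abs{\det A_\la}^{1/2}g_\la(A_\la(x-x_\la)),\qquad A_\la=\operatorname{diag}(s_\la,s_\la^\alpha,\dots,s_\la^\alpha)O_\la,
$$
where $s_\la\ge1$ and $O_\la$ is an orthogonal matrix taking $\om_\la$ to the first coordinate direction. Write $\eta=(\eta_1,\eta')$. The $\psi_\la$ are \textit{$\alpha$-molecules of order $(N_1,N_2,N_3)$} if
$$
|\partial^\beta\hat g_\la(\eta)|\lesssim\min\left(1,s_\la^{-1}+\abs{\eta_1}+s_\la^{\alpha-1}\abs{\eta'}\right)^{N_2}(1+\abs{\eta})^{-N_3},\qquad\abs{\beta}\le N_1.
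$$
For $n=2$ this includes the molecules of \cite{GK,GKKS}. Those with $\alpha=1/2$ are called parabolic, and the curvelets of \cite{CD} are parabolic molecules of every order. We claim that the two-sided form of \eqref{mom} holds if
\begin{equation}\label{order}
\min(2N_1,\,2N_2,\,2N_3-n)>\frac{n}{\min(\alpha,1-\alpha)}.
\end{equation}

Choose $p$ strictly between the two sides of \eqref{order}, and write $s=s_\la$. By Plancherel's theorem $\int\abs{y}^p\abs{g_\la}^2dy\lesssim1$, so the spatial moment is $\lesssim s^{-\alpha p}$. Next put $\xi=A_\la^T\eta$, $t=s^{\alpha-1}$ and $\rho=(\eta_1^2+t^2\abs{\eta'}^2)^{1/2}$. Then $d([\xi],\om_\la)\lesssim t\abs{\eta'}/\rho\le1$. Since $p\le2N_2$,
$$
d([\xi],\om_\la)^p|\hat g_\la(\eta)|^2\lesssim\left(s^{-2N_2}+t^p\abs{\eta'}^p\right)(1+\abs{\eta})^{-2N_3}.
$$
So the angular moment is $\lesssim s^{-2N_2}+s^{-(1-\alpha)p}$. All three exponents $\alpha p$, $2N_2$ and $(1-\alpha)p$ exceed $n$. Finally, $\abs{\xi}\le s\abs{\eta}$ gives the last bound in \eqref{mom}. If every $\hat g_\la$ is supported in $\{\eta_1\ge0\}$, the same computation gives the one-sided form.
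\end{example}

The remaining examples are \textit{affine systems}. These have the form
\begin{equation}\label{affine}
\psi_{\nu,k}(x)=\abs{\det A_\nu}^{1/2}g_\nu(A_\nu x-k),\qquad k\in\LL,
\end{equation}
where $\LL$ is a lattice and the matrices $A_\nu$ are invertible. We take $x_{\nu,k}=A_\nu^{-1}k$, and a direction $\om_\nu$ independent of $k$. Suppose that $\norm{A_\nu^{-1}}\lesssim1$ for the indices $\nu$ occurring in $\La_0$. Comparing volumes, we see that every translate of a compact set $F$ contains at most $C_F\abs{\det A_\nu}$ of the points $x_{\nu,k}$, $k\in\LL$. After the substitution $y=A_\nu x-k$, both sums in A.3 are therefore at most $C_F$ times
\begin{equation}\label{aff1}
\sum_\nu\abs{\det A_\nu}\int_{\abs{A_\nu^{-1}y}>r}\abs{g_\nu(y)}^2dy.
\end{equation}
In the same way, the sum in A.4 is at most $C_F$ times
\begin{equation}\label{aff2}
\sum_\nu\abs{\det A_\nu}\int_{d([A_\nu^T\eta],\om_\nu)>r}\abs{\hat g_\nu(\eta)}^2d\eta.
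\end{equation}

\begin{example}\label{wavelets} Wavelets. Let $a>1$, and consider
\begin{equation}\label{wav}
\psi^l_{j,k}(x)=a^{jn/2}\psi^l(a^jx-k),\qquad 1\le l\le L,\quad j\in\Z,\quad k\in\LL.
\end{equation}
Assume that $\int\abs{x}^n|\psi^l|^2dx<\infty$ for all $l$. Let $\La_0$ consist of the indices with $j\ge0$, and let $\Om=\{1<\abs{x}<a\}$. The sum \eqref{aff1} is
$$
\sum_l\sum_{j\ge0}a^{jn}\int_{\abs{y}>ra^j}|\psi^l|^2dy\lesssim r^{-n}\sum_l\int\abs{y}^n|\psi^l|^2dy,
$$
so A.3 holds. The function $\Phi=\sum_{l,k}|\psi^l(\cdot-k)|^2$ is locally integrable, and the sets $a^j\Om$, $j<0$, are disjoint subsets of the unit ball. Hence
$$
\sum_{j<0}\sum_{l,k}\int_\Om|\psi^l_{j,k}|^2dx=\sum_{j<0}\int_{a^j\Om}\Phi\,dy<\infty,
$$
which is \eqref{rest1}. If each $\hat\psi^l$ vanishes outside a set $\{d([\xi],\om_l)\le\delta\}$, we obtain a system of aperture $\delta$ with $\Gamma=\Sigma$.
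\end{example}

\begin{example}\label{shear} Shearlets. Let $n=2$ and
$$
A_{j,q}=\begin{pmatrix}2^j&q2^{j/2}\\0&2^{j/2}\end{pmatrix}.
$$
The \textit{full shearlet system} of finitely many generators $\psi$ is the system \eqref{affine} with all $j,q\in\Z$. A \textit{cone-adapted shearlet system} has three parts. The first is the system \eqref{affine} with $j\ge0$ and $\abs{q}\le\lceil2^{j/2}\rceil$. The second is obtained from another system of this kind by interchanging the coordinates. The third consists of the lattice translates of finitely many functions in $L^2(\R^2)$. By the generators we mean those of the first two parts. Suppose that each generator satisfies
\begin{equation}\label{shmom}
\int(y_1^2+y_2^4)\abs{\psi(y)}^2dy+\int\abs{\eta_2/\eta_1}^4|\hat\psi(\eta)|^2d\eta<\infty.
\end{equation}
For $j\ge0$ and $\abs{q}\lesssim2^{j/2}$ we have $|A_{j,q}^{-1}y|\lesssim2^{-j}\abs{y_1}+2^{-j/2}\abs{y_2}$, and the determinants at a fixed $j$ add up to $O(4^j)$. So the first integral in \eqref{shmom} makes \eqref{aff1} finite. The vector $A_{j,q}^T\eta$ has slope $2^{-j/2}(q+\eta_2/\eta_1)$. If $\om_{j,q}$ is the line of slope $2^{-j/2}q$, then
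$$
d([A_{j,q}^T\eta],\om_{j,q})\le2^{-j/2}\abs{\eta_2/\eta_1}.
$$
So the second integral makes \eqref{aff2} finite for every $r>0$. The third part adds only finitely many terms to these sums. Thus a cone-adapted system satisfying \eqref{shmom} is a two-sided system of aperture zero.
\end{example}

\subsection{Singular Integral Operators and Their Index}

We begin with a standard fact.

\begin{lm}\label{commutator}
If $f\in C_0(\R^n)$ and $m\in C(\Sigma)$, then $M_fm(D)\equiv m(D)M_f$.
\end{lm}

\begin{proof}
By uniform approximation we may assume that $\hat f\in C_c(\R^n)$. On the Fourier side the commutator has the kernel $\hat f(\xi-\eta)(m([\eta])-m([\xi]))$. This kernel is bounded, is supported in a band around the diagonal, and tends to zero at infinity. Its part with $\abs{\xi}\le R$ is Hilbert--Schmidt. By Schur's test, the norm of the rest tends to zero as $R\to\infty$.
\end{proof}

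Let $X=\R^n\times S^{n-1}$, oriented as the boundary of $\R^n\times\{\abs{\xi}\le1\}$. By a \textit{symbol} we mean a continuous map $\sigma:X\to GL_N(\C)$ which equals $I$ outside a compact set. The degree of a smooth symbol is
\begin{equation}\label{degree}
\deg\sigma=\frac{(n-1)!}{(2\pi i)^n(2n-1)!}\int_X\tr(\sigma^{-1}d\sigma)^{2n-1}.
\end{equation}
It is additive under products and homotopy invariant, and so is defined for all symbols. By Bott's theorem, the same integral over $S^{2n-1}$ defines an isomorphism $\pi_{2n-1}(U(N))\to\Z$ for $N\ge n$. We use the index theorem in the following form; see \cite{AS}, \cite{Fe} and \cite[Section 19.3]{Hor}.

\begin{thm}[Index Theorem]\label{index}
Let $\sigma(x,\om)=I+\sum_if_i(x)m_i(\om)$ be a symbol, where the sum is finite, $f_i\in C_c(\R^n;M_N(\C))$ and $m_i\in C(S^{n-1})$. Then
$$
T_\sigma=I+\sum_iM_{f_i}m_i(D)
$$
is a Fredholm operator on $L^2(\R^n;\C^N)$, and $\ind T_\sigma=\pm\deg\sigma$. The sign depends only on $n$.
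\end{thm}

The theorem is usually stated for smooth $f_i$ and $m_i$, with the multipliers cut off near $\xi=0$. The cutoff changes $T_\sigma$ by a compact operator, and the continuous case follows by uniform approximation.

\begin{lm}\label{symbol}
Suppose that $\Sigma$ is one-sided, or that $n$ is even. For every nonempty open $\Gamma\subset\Sigma$ there is a symbol $\sigma=I+\sum_if_im_i$ with $\norm{\sigma^{-1}}_\infty\le2$ and $\ind T_\sigma\ne0$, where the sum is finite, the $f_i$ are supported in the unit ball, and the $m_i$ are Lipschitz functions on $\Sigma$ with compact support in $\Gamma$.
\end{lm}

\begin{proof}
Let $\tau(x,\om)=(x,-\om)$. Choose a coordinate ball $O$ in the set $\{(x,\om)\in X:\abs{x}<1,\ [\om]\in\Gamma\}$ with $O\cap\tau(O)=\emptyset$. A generator of $\pi_{2n-1}(U(n))$ gives a smooth unitary symbol $\sigma_0$ of degree one which equals $I$ outside a compact subset of $O$. In the two-sided case, replace $\sigma_0$ by $\sigma_0\cdot(\sigma_0\circ\tau)$. This symbol is invariant under $\tau$. It has degree two, because $\tau$ preserves the orientation of $X$ when $n$ is even. In both cases $\sigma_0$ is a function on $\R^n\times\Sigma$ and has nonzero degree.

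Take a finite Lipschitz partition of unity $\{m_i\}$ on $\Sigma$, choose $\om_i\in\supp m_i$, and put $f_i=\sigma_0(\cdot,\om_i)-I$. Discard the terms with $f_i=0$. If the supports of the $m_i$ are small enough, the remaining ones lie in $\Gamma$, and $\sigma=I+\sum f_im_i$ satisfies $\norm{\sigma-\sigma_0}_\infty\le1/2$. Then $\norm{\sigma^{-1}}_\infty\le2$ and $\deg\sigma=\deg\sigma_0\ne0$.
\end{proof}

\subsection{Schur's Test for Affine Systems}

The next estimate is a weighted form of a familiar bound; compare \cite[Chapter 3]{Da}. It will let us perturb the generators of an affine system.

\begin{lm}\label{schur}
Consider the system \eqref{affine} with $g_\nu=g$ for all $\nu$, and let $\LL^*$ be the dual lattice. Suppose that a function $h$, positive almost everywhere, satisfies
$$
\sum_\nu h(A_\nu^{-T}\xi)\le C_1,\qquad\sum_{v\in\LL^*}\frac{\abs{\hat g(\eta+v)}^2}{h(\eta+v)}\le C_2
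$$
almost everywhere. Then $\norm{S}^2\le C_1C_2/\operatorname{covol}(\LL)$.
\end{lm}

\begin{proof}
Let $f\in L^2(\R^n)$ and $u_\nu(\eta)=\abs{\det A_\nu}^{1/2}\hat f(A_\nu^T\eta)$. By Parseval's identity on $\R^n/\LL^*$ and the Cauchy--Schwarz inequality,
\begin{align*}
\operatorname{covol}(\LL)\sum_k\abs{\langle f,\psi_{\nu,k}\rangle}^2
&=\int_{\R^n/\LL^*}\Big|\sum_{v\in\LL^*}u_\nu(\eta+v)\overline{\hat g(\eta+v)}\Big|^2d\eta\\
&\le C_2\int\abs{u_\nu}^2h\,d\eta=C_2\int|\hat f(\xi)|^2h(A_\nu^{-T}\xi)\,d\xi.
\end{align*}
Now sum over $\nu$.
\end{proof}

\subsection{Geometric Decomposition of \texorpdfstring{$\R^n$ and $\Sigma$}{Position and Direction}}

\begin{lm}\label{cover}
Let $Y$ be $\R^n$ or $\Sigma$, with its metric $d$, and let $r>0$. There are points $y_j\in Y$ and a partition of $Y$ into Borel sets $F_j\subset\{d(\cdot,y_j)<r\}$ such that no point lies in more than $5^n$ of the sets $G_j=\{d(\cdot,y_j)\le2r\}$.
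\end{lm}

\begin{proof}
Let $\{y_j\}$ be a maximal $r$-separated set, and assign each point to the first $y_j$ at distance less than $r$ from it. Comparing volumes shows that a Euclidean ball of radius $2r$ contains at most $5^n$ points of an $r$-separated set. In the two-sided case, fix a unit vector representing the given point and apply this to the nearest representatives of the $y_j$.
\end{proof}

\section{Reproducing kernel thesis for wave packets}\label{rkt}

A wave packet is an approximate eigenvector of $M_fm(D)$, with eigenvalue $f(x_\la)m(\om_\la)$. In this section we pass from this statement about individual vectors to a statement about operators. Let $\Delta_{f,m}$ be the diagonal operator on $\ell^2(\La)$ with entries $f(x_\la)m(\om_\la)$ for $\la\in\La_0$ and $0$ for $\la\in\La_1$.

\begin{thm}\label{diagonal}
Let $\{\psi_\la\}$ be a wave packet system of aperture $\delta$. Let $f\in C_c(\Om)$, and let $m$ be a Lipschitz function on $\Sigma$ with compact support in $\Gamma$. Then
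$$
\norm{M_fm(D)S-S\Delta_{f,m}}_e\le4\cdot5^{n/2}\,\delta\norm{f}_\infty\Lip(m)\norm{S}.
$$
In particular, this operator is compact if $\delta=0$.
\end{thm}

The proof rests on the following proposition, which adapts the localization step in \cite[Section 4]{MW}. We write $\osc_\rho(h)$ for the supremum of $\abs{h(y)-h(y')}$ over $d(y,y')\le\rho$.

\begin{prop}\label{local}
Let $Y$ be $\R^n$ or $\Sigma$, let $\pi:\R^n\to Y$ be measurable, and let $h$ be a bounded continuous function on $Y$. Let $T:\ell^2(I)\to L^2(\R^n)$ be bounded, put $u_\la=Te_\la$, and let points $z_\la\in Y$, $\la\in I$, be given. Denote by $\Delta_h$ the diagonal operator with entries $h(z_\la)$. If for some $r>0$
\begin{equation}\label{tail}
\sum_{\la\in I}\int_{d(\pi(x),z_\la)>r}\abs{h(\pi(x))-h(z_\la)}^2\abs{u_\la(x)}^2dx<\infty,
\end{equation}
then
$$
\norm{M_{h\circ\pi}T-T\Delta_h}_e\le2\cdot5^{n/2}\osc_{2r}(h)\norm{T}.
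$$
\end{prop}

\begin{proof}
Put $E=M_{h\circ\pi}T-T\Delta_h$, and take $y_j$, $F_j$ and $G_j$ from Lemma~\ref{cover}. Let $P_j$ be the coordinate projection onto $\{\la:z_\la\in F_j\}$, and let $Q_j$ be multiplication by the indicator function of $\pi^{-1}(G_j)$. On finitely supported sequences,
$$
E=\sum_jQ_jEP_j+\sum_j(I-Q_j)EP_j.
$$
If $z_\la\in F_j$ and $\pi(x)\notin G_j$, then $d(\pi(x),z_\la)>r$. Since $Ee_\la=(h\circ\pi-h(z_\la))u_\la$, condition \eqref{tail} shows that the second sum is a Hilbert--Schmidt operator.

For the first sum we write
$$
Q_jEP_j=Q_jM_{h\circ\pi-h(y_j)}TP_j+Q_jT(h(y_j)-\Delta_h)P_j.
$$
Each of the two terms has norm at most $\osc_{2r}(h)\norm{T}$. By the bounded overlap of the sets $G_j$,
$$
\Big\|\sum_jQ_jEP_jc\Big\|^2\le5^n\sum_j\norm{Q_jEP_jc}^2\le4\cdot5^n\osc_{2r}(h)^2\norm{T}^2\sum_j\norm{P_jc}^2.
$$
The last sum equals $\norm{c}^2$, and the proposition follows.
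\end{proof}

\begin{proof}[Proof of Theorem~\ref{diagonal}]
Let $F=\supp f$. Let $\Delta_f$ and $\Delta_m$ be the diagonal operators on $\ell^2(\La_0)$ with entries $f(x_\la)$ and $m(\om_\la)$.

First apply Proposition~\ref{local} with $Y=\R^n$, $\pi(x)=x$, $h=f$ and $T=S_0$. We have
$$
\abs{f(x)-f(x_\la)}^2\le2\norm{f}_\infty^2(1_F(x)+1_F(x_\la)),
$$
so A.3 gives \eqref{tail} for every $r>0$. Since $f$ is uniformly continuous, letting $r\to0$ gives
\begin{equation}\label{position}
M_fS_0\equiv S_0\Delta_f.
\end{equation}

Next take $Y=\Sigma$, $\pi(\xi)=[\xi]$, $h=m$, $I=\{\la\in\La_0:x_\la\in F\}$ and $u_\la=\hat\psi_\la$. By A.4, condition \eqref{tail} holds for every $r>\delta$. The range of $\Delta_f$ lies in $\ell^2(I)$ and $\osc_{2r}(m)\le2r\Lip(m)$. Letting $r$ decrease to $\delta$, we get
$$
\norm{(m(D)S_0-S_0\Delta_m)\Delta_f}_e\le4\cdot5^{n/2}\,\delta\norm{f}_\infty\Lip(m)\norm{S}.
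$$
By Lemma~\ref{commutator} and \eqref{position},
$$
M_fm(D)S_0\equiv m(D)S_0\Delta_f=S_0\Delta_m\Delta_f+(m(D)S_0-S_0\Delta_m)\Delta_f.
$$
This proves the estimate on $\ell^2(\La_0)$. On $\ell^2(\La_1)$ the operator in the theorem is compact by A.5.
\end{proof}

\section{Nonexistence of bases}\label{bases}

We can now prove the main result.

\begin{thm}\label{main}
Let $\{\psi_\la\}$ be a wave packet system of aperture $\delta$ in $L^2(\R^n)$. Suppose that it is one-sided, or that $n$ is even.
\begin{itemize}
\item[(a)] If $\delta=0$, then $S$ is not Fredholm. In particular, the system is not a Riesz basis, and it cannot be made into one by adding and removing finitely many functions.
\item[(b)] If the system is a Riesz basis, then
$$
\delta\ge\frac{c}{\norm{S}\norm{S^{-1}}},
$$
where $c>0$ depends only on $n$ and $\Gamma$.
\end{itemize}
\end{thm}

\begin{proof}
Take the symbol $\sigma=I+\sum f_im_i$ of Lemma~\ref{symbol}, with values in $GL_N(\C)$. Translations and positive dilations commute with every $m(D)$. We may therefore move the supports of the $f_i$ into $\Om$ without changing $\ind T_\sigma$, $\norm{\sigma^{-1}}_\infty$ or the norms $\norm{f_i}_\infty$.

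Let $\mathbf S=S\otimes I_N$. Let $\Delta$ be the block diagonal operator on $\ell^2(\La;\C^N)$ with blocks $\sigma(x_\la,\om_\la)$ for $\la\in\La_0$ and $I$ for $\la\in\La_1$. It is invertible, and $\norm{\Delta^{-1}}\le2$. Applying Theorem~\ref{diagonal} to each matrix entry of each $f_i$, we obtain
$$
T_\sigma\mathbf S=\mathbf S\Delta+E,\qquad\norm{E}_e\le C_0\delta\norm{S},
$$
where $C_0$ depends only on $n$ and $\Gamma$.

(a) Here $E$ is compact. If $S$ were Fredholm, we would have
$$
\ind T_\sigma+\ind\mathbf S=\ind\mathbf S+\ind\Delta=\ind\mathbf S.
$$
This contradicts $\ind T_\sigma\ne0$.

(b) The operator $\mathbf S\Delta$ is invertible, and its inverse has norm at most $2\norm{S^{-1}}$. If $2C_0\delta\norm{S}\norm{S^{-1}}<1$, then $\mathbf S\Delta+E$ is a compact perturbation of an invertible operator. Since $\mathbf S$ is invertible, this again forces $\ind T_\sigma=0$. So (b) holds with $c=1/(2C_0)$.
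\end{proof}

\subsection{Curvelets}

A Riesz basis satisfies A.1 and is bounded below in norm. So Examples~\ref{moments} and~\ref{molecules} give the following corollary, in which the positions, scales and directions are arbitrary.

\begin{cor}\label{curvelets}
No Riesz basis of $L^2(\R^n)$ satisfies the one-sided form of \eqref{mom}. If $n$ is even, none satisfies the two-sided form, and none consists of $\alpha$-molecules whose order satisfies \eqref{order}. In particular, no Riesz basis of $L^2(\R^2)$ consists of parabolic molecules with $N_1\ge3$, $N_2>2$ and $N_3>3$.
\end{cor}

The condition $\ep>0$ in \eqref{mom} is necessary. The proof uses Bourgain's idea \cite{Bou} of spreading a missing vector thinly over many localized ones.

\begin{prop}\label{sharp}
Let $n=2$ and $p\ge4$. There is an orthonormal basis of $L^2(\R^2)$ which satisfies the one-sided form of \eqref{mom} with $\ep=0$.
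\end{prop}

\begin{proof}
Let $\varphi$ be a Schwartz function on $\R^2$ with orthonormal integer translates and $\supp\hat\varphi\subset[-1,1]^2$, such as a product of two Meyer scaling functions. For large $j$, the annulus $\{2^j<\abs{\xi}<2^{j+1}\}$ contains $\simeq2^{j/2}$ disjoint rectangles with a radial side of length $2^{j-1}$ and a tangential side of length $2^{j/2}$. Carry the translates of $\varphi$ to each rectangle by an affine change of the frequency variable, and keep those centered in the unit disc. We obtain an orthonormal system $\{g_\la\}$ with $\simeq4^j$ elements of scale $s_\la=2^j$. Let $x_\la$ be the center of $g_\la$ and $\om_\la$ the direction of the center of its rectangle. For every $q>0$,
\begin{equation}\label{good}
\int\abs{x-x_\la}^q\abs{g_\la}^2dx+\int d([\xi],\om_\la)^q\abs{\hat g_\la}^2d\xi\le C_qs_\la^{-q/2},
\end{equation}
and $\abs{\xi}\le2s_\la$ on the support of $\hat g_\la$.

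A function with Fourier transform in $C_c^\infty$ is orthogonal to all but finitely many $g_\la$. So the Gram--Schmidt process gives an orthonormal basis $\{f_i\}$ of $\{g_\la\}^\perp$ with $\hat f_i\in C_c^\infty$. Divide the set of scales into infinite sets $J_i$, one for each $i$.

Fix $i$, and list the $g_\la$ with scales in $J_i$ as $g_1,g_2,\dots$, with $s_1\le s_2\le\cdots$. Then $\sum s_k^{-2}=\infty$. There is $M_i\ge1$ such that every unit vector $h$ in the span of $f_i,g_1,\dots,g_k$ satisfies
\begin{equation}\label{carrier}
\int(1+\abs{x})^p\abs{h}^2dx\le M_i^2,\qquad\int\abs{\xi}|\hat h|^2d\xi\le M_i^2s_k.
\end{equation}
The second bound follows from the frequency supports. The first is trivial on $\{\abs{x}\le2\}$. Outside this disc it follows from the Cauchy--Schwarz inequality, because \eqref{good} gives $\sum_\la\int_{\abs{x}>2}(1+\abs{x})^p\abs{g_\la}^2dx<\infty$.

Define $\theta_k\in(0,\pi/2)$ by $\sin\theta_k=1/(M_is_k)$. Put $h_0=f_i$ and
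$$
b_k=\cos\theta_k\,g_k+\sin\theta_k\,h_{k-1},\qquad h_k=\cos\theta_k\,h_{k-1}-\sin\theta_k\,g_k.
$$
Then $b_1,\dots,b_k,h_k$ is an orthonormal basis of the span of $f_i,g_1,\dots,g_k$. Since $\sum\sin^2\theta_k=\infty$, the products $\prod_{l<t\le k}\cos\theta_t$ tend to zero as $k\to\infty$. Thus $\langle h_k,f_i\rangle\to0$, and $\langle h_k,g_l\rangle\to0$ for every $l$. It follows that $\{b_k\}$ is an orthonormal basis of the closed span of $f_i,g_1,g_2,\dots$. Give $b_k$ the position, direction and scale of $g_k$. By \eqref{good} and \eqref{carrier}, it satisfies \eqref{mom} with $\ep=0$ and with constants independent of $i$. The union over $i$ is the required basis.
\end{proof}

\subsection{Shearlets}

\begin{cor}\label{shearlets}
\leavevmode
\begin{itemize}
\item[(a)] A cone-adapted shearlet system whose generators satisfy \eqref{shmom} is not a Riesz basis of $L^2(\R^2)$.
\item[(b)] A full or cone-adapted shearlet system is not a Riesz basis of $L^2(\R^2)$ if each generator has a continuous Fourier transform and, for some $\ep>0$,
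\begin{equation}\label{envelope}
|\hat\psi(\eta)|\lesssim\min\left(\abs{\eta_1},\abs{\eta_1}^{-1}\right)^{1/2+\ep}(1+\abs{\eta_2})^{-1-\ep}.
\end{equation}
\end{itemize}
\end{cor}

\begin{proof}
Part (a) follows from Example~\ref{shear} and Theorem~\ref{main}. For (b), fix $0<\beta<\ep$ and put
\begin{align*}
h(\eta)&=\min\left(\abs{\eta_1}^{1+\beta},\abs{\eta_1}^{-\beta}\right)(1+\abs{\eta_2})^{-1-\beta},\\
w(\eta)^2&=h(\eta)(1+\abs{\eta_1})^{-1-\beta}(1+\abs{\eta_2})^{-1-\beta}.
\end{align*}
We have $A_{j,q}^{-T}\xi=(t_j,\,2^{-j/2}\xi_2-qt_j)$ with $t_j=2^{-j}\xi_1$. Summing first over $q$ gives
$$
\sum_{j,q\in\Z}h(A_{j,q}^{-T}\xi)\lesssim\sum_{j\in\Z}\min\left(\abs{t_j},\abs{t_j}^{-1}\right)^\beta\lesssim1.
$$
By Lemma~\ref{schur}, the synthesis operator of the full system of a generator $g$ has norm $\lesssim\norm{\hat g/w}_\infty$. By \eqref{envelope}, $\hat\psi/w$ belongs to $C_0(\{\eta_1\ne0\})$. So $\hat\psi$ can be approximated in this weighted norm by functions in $C_c^\infty(\{\eta_1\ne0\})$. Invertibility is an open condition. We may therefore assume that every $\hat\psi$ is smooth and supported in $\{K^{-1}\le\abs{\eta_1}\le K,\ \abs{\eta_2}\le K\}$ for some $K$. The cone-adapted case now follows from (a).

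For the full system, let $\Om=\R^2$ and let $\Gamma$ be the set of lines with slope in $(-1,1)$. Let $\La_0$ consist of the indices with $j\ge0$ and $\abs{q}\le2^{j/2}+K^2$. The estimates in Example~\ref{shear} give A.3 and A.4 with $\delta=0$. If $j\ge0$ and $\abs{q}>2^{j/2}+K^2$, the frequency support contains only vectors whose slope exceeds $1$ in absolute value. If $j<0$, then $\abs{\xi_1}\le K$ on the frequency support, so $\abs{\xi}\le2K$ wherever $[\xi]\in\Gamma$. Thus \eqref{rest2} holds on $\La_1$, and Theorem~\ref{main} applies.
\end{proof}

Continuity cannot be dropped from (b), as examples of the type in \cite{GLLWW} show. Let $E=[1,2]\times[0,1]$ and $E'=\{1\le\eta_2\le\eta_1\le2\}$. Each of the sets $E$, $-E$ and $E'\cup(-E')$ tiles the plane under $\Z^2$, and their union tiles it under the matrices $A_{j,q}^T$. Their indicator functions satisfy \eqref{envelope}, and they are the Fourier transforms of three generators of an orthonormal full shearlet system.

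\subsection{Wavelets in the Hardy Space}

Recall that $H^2(\R)$ consists of the $f\in L^2(\R)$ with $\hat f=0$ on $(-\infty,0)$. Any one of the three parts of the next corollary answers Seip's question.

\begin{cor}\label{hardy}
Let $\psi^1,\dots,\psi^L\in H^2(\R)$ and $\ep>0$.
\begin{itemize}
\item[(a)] If $\int\abs{x}|\psi^l(x)|^2dx<\infty$ for all $l$, then the system \eqref{wav} is not a Riesz basis of $H^2(\R)$, for any dilation $a>1$ and any lattice.
\item[(b)] The same holds if each $\hat\psi^l$ is continuous and $|\hat\psi^l(\xi)|\lesssim\min(\xi^\ep,\xi^{-1/2-\ep})$ for $\xi>0$.
\item[(c)] If $|\psi^l(x)|\lesssim(1+\abs{x})^{-1-\ep}$ for all $l$, then no family of functions of the form $t^{-1/2}\psi^l((x-u)/t)$, with arbitrary parameters $u\in\R$ and $t>0$, is a Riesz basis of $H^2(\R)$.
\end{itemize}
\end{cor}

\begin{proof}
Suppose that the family is a Riesz basis of $H^2(\R)$. Adjoin an orthonormal basis of $H^2(\R)^\perp$, and put its indices in $\La_1$. The result is a Riesz basis of $L^2(\R)$. Take $\Sigma=\{\pm1\}$, $\Gamma=\{1\}$ and $\om_\la=1$. Then A.4 holds with $\delta=0$, and the adjoined functions satisfy \eqref{rest2}. By Theorem~\ref{main}, we reach a contradiction once we have verified A.3 for the fine scales and \eqref{rest1} for the coarse ones.

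(a) This was done in Example~\ref{wavelets}.

(b) Fix $0<\beta<\ep$. Put $h(\eta)=\min(\abs{\eta},\abs{\eta}^{-1})^\beta$ and $w^2=h\,(1+\abs{\eta})^{-1-\beta}$. By Lemma~\ref{schur}, the synthesis operator of a generator $g$ has norm $\lesssim\norm{\hat g/w}_\infty$. Since $\hat\psi^l/w\in C_0((0,\infty))$, we can perturb the generators so that $\hat\psi^l\in C_c^\infty((0,\infty))$ and the system is still a Riesz basis of $H^2(\R)$. This contradicts (a).

(c) Consider the boxes
$$
B_{j,k}=\{(u,t):k2^{-j}\le u<(k+1)2^{-j},\ 2^{-j-1}<t\le2^{-j}\},\qquad j,k\in\Z.
$$
Each box contains the parameters of a bounded number of basis elements. Indeed, a translation and a dilation carry $B_{j,k}$ to $B_{0,0}$. The functions with parameters in $B_{0,0}$ form a precompact set in $L^2(\R)$, while the elements of a Riesz basis are uniformly separated in norm.

Let $\Om=\R$, let $\La_0$ consist of the elements with $t\le1$, and let $x_\la=u$. An element with parameters in $B_{j,k}$ satisfies
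$$
\abs{\psi_\la(x)}^2\lesssim2^j\left(1+|2^jx-k|\right)^{-2-2\ep}.
$$
Hence the elements of a fixed level $j$ satisfy $\sum\abs{\psi_\la(x)}^2\lesssim2^j$. Summing over $j<0$ gives \eqref{rest1}. For $j\ge0$, the same bound shows that level $j$ contributes at most $C_{F,r}2^j2^{-j(1+2\ep)}$ to each sum in A.3. So A.3 holds.
\end{proof}

All three parts are sharp. The function with $\hat\psi=1_{[1,2]}$ generates an orthonormal basis of $H^2(\R)$ with $a=2$ and $\LL=\Z$. It satisfies $\int\abs{x}^t\abs{\psi}^2dx<\infty$ for every $t<1$, the size condition in (b), and $\abs{\psi(x)}\lesssim(1+\abs{x})^{-1}$.

\subsection{Directional Wavelets}

We turn to bases with a fixed finite number of directions. Let $n=2$, and suppose that the system \eqref{wav} is a Riesz basis with $\int\abs{x}^2|\psi^l|^2dx<\infty$ for all $l$. If each $\hat\psi^l$ is supported in a double cone $\{d([\xi],\om_l)\le\delta\}$, then Example~\ref{wavelets} and Theorem~\ref{main}(b) give $\delta\ge c/(\norm{S}\norm{S^{-1}})$ with an absolute constant $c$. For orthonormal bases we can give an explicit angle.

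\begin{thm}\label{rightangle}
Suppose that the system \eqref{wav} is an orthonormal basis of $L^2(\R^2)$, and that $\int\abs{x}^2|\psi^l|^2dx<\infty$ for all $l$. Then some $\hat\psi^l$ is not supported in any double cone of opening angle less than $\pi/2$.
\end{thm}

\begin{proof}
Identify the two-sided $\Sigma$ with $\R/\pi\Z$ by the polar angle $\theta$. Suppose that each $\hat\psi^l$ is supported in $\{[\xi]\in I_l\}$, where $I_l$ is a closed arc of length less than $\pi/2$. Let $P_l$ be the orthogonal projection onto the closed span of $\{\psi^l_{j,k}\}_{j,k}$. Then $\sum P_l=I$ and $P_l=1_{I_l}(D)P_l$.

Take $\Om$ and $\La_0$ from Example~\ref{wavelets}, and let $f\in C_c(\Om)$ be real. By \eqref{position} and \eqref{rest1}, $M_f\equiv S\Delta_{f,1}S^*$. This operator commutes with every $P_l$. So each $P_l$ commutes with $M_f$ modulo compact operators.

Choose a real continuous function $\phi_l$ on $\Sigma$ which is a branch of $\theta$ on $I_l$, and define
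$$
W_t=\sum_le^{2it\phi_l}(D)P_l,\qquad0\le t\le1.
$$
Two of the arcs cannot cover $\Sigma$, so $I_l\cap I_{l'}$ is connected or empty. Hence $\phi_l-\phi_{l'}$ is constant on it, and $P_{l'}e^{2it(\phi_l-\phi_{l'})}(D)P_l$ is a multiple of $P_{l'}P_l$. It follows that $W_t^*W_t=I$. Thus $W_t$ is a norm continuous path of isometries starting at $W_0=I$, and therefore consists of unitaries. It ends at $W_1=u(D)$, where $u=e^{2i\theta}$. By Lemma~\ref{commutator}, every $W_t$ commutes with $M_f$ modulo compact operators.

Let $\mathfrak p$ be a smooth $2\times2$ projection-valued function on $\R^2$ with Chern number one, equal to a constant $\mathfrak p_0$ outside a compact subset of $\Om$. The operators
$$
T_t=(\mathfrak pW_t+I-\mathfrak p)(\mathfrak p_0W_t+I-\mathfrak p_0)^*
$$
on $L^2(\R^2;\C^2)$ are unitary modulo compact operators, and they depend continuously on $t$. Since $T_0=I$, we get $\ind T_1=0$. On the other hand, $T_1=T_\sigma$ for the symbol
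$$
\sigma=(\mathfrak pu+I-\mathfrak p)(\mathfrak p_0u+I-\mathfrak p_0)^*.
$$
By the standard computation for the Bott map, the integral \eqref{degree} for this symbol is, up to sign, the Chern number of $\mathfrak p$ times the winding number of $u$ on $S^1$. This product equals two, which contradicts Theorem~\ref{index}.
\end{proof}

\begin{rem}
The parity assumption in Theorem~\ref{main} cannot simply be omitted. For $n=1$, Meyer's wavelet basis is a two-sided system of aperture zero. For odd $n$ the map $\tau$ reverses orientation, so every $\tau$-invariant symbol has degree zero and our argument gives nothing. In particular, we have not decided whether $L^2(\R^3)$ has a basis of real-valued curvelets or shearlets.
\end{rem}

\end{document}
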